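# The sharp thickness condition for the regularity of a free boundary, with application to the Pompeiu problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $u$ and an open set $\Omega\subset\mathbb R^N$ satisfy
$$\Delta u=\chi_\Omega\ \text{ in }B_1,\qquad u=|\nabla u|=0\ \text{ in }B_1\setminus\Omega,\qquad 0\in\partial\Omega .$$
Caffarelli, Karp and Shahgholian proved that $\partial\Omega$ is analytic near the origin if, at a single scale $r$, the relative width of the complement of $\Omega$ exceeds an unspecified modulus $\sigma(r)$.

We determine the best modulus. It has order $r^{1/2}$ for $N=2$. It is asymptotic to $4e^{-3/2}\exp\big(-\sqrt{\frac12\log(1/r)}\big)$ for $N=3$, and to an explicit multiple of $(\log(1/r))^{-1/(N-3)}$ for $N\ge4$. For $N\ge3$ the constants are attained by a one-sided cusp, which lies in no proper real analytic set. In these dimensions the criterion also applies to domains without the Pompeiu property.

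## 1. Introduction

This paper concerns the overdetermined problem
$$\Delta u+\kappa u=\chi_\Omega\ \text{ in }B_1,\qquad u=|\nabla u|=0\ \text{ in }B_1\setminus\Omega, \tag{1.1}$$
where $\Omega\subset\mathbb R^N$ is open, $0\le\kappa\le1$, and $u$ may change sign. For $\kappa=0$ it expresses that the exterior Newtonian potential of $\Omega$ continues harmonically across $\partial\Omega$. The case $\kappa=1$ arises in the Pompeiu problem.

The main theorem of [CKS] says that $\partial\Omega$ is smooth wherever the complement of $\Omega$ is not too thin. We ask exactly how thin it may be. Two definitions are needed.

**Definition 1.1.** The class $P(M)$ consists of the solutions $u\in C^1(B_1)$ of (1.1) with $|u|\le M$ and $0\in\partial\Omega$. The *contact set* of $u$ is $\Lambda=\{u=|\nabla u|=0\}$. We call $\partial\Omega$ *regular in $B_\rho$* if it is a real analytic hypersurface there and, after a rotation, $\Omega\cap B_\rho=\{x_N>f(x')\}\cap B_\rho$ with $f$ $1$-Lipschitz.

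**Definition 1.2.** The *minimal diameter* $\mathrm{MD}(E)$ is the least width of a slab containing $E$. We put
$$\delta_r(u)=\mathrm{MD}(\Lambda\cap B_r)/r .$$

Theorem III of [CKS] provides a modulus of continuity $\sigma$ such that $\delta_r(u)>\sigma(r)$, for one $r$, makes $\partial\Omega$ a $C^1$ graph in $B_{cr^2}$. The modulus comes from a compactness argument. With $\omega=|\mathbb S^{N-2}|/|\mathbb S^{N-1}|$, set
$$\sigma_3(r)=4e^{-3/2}\exp\Big(-\sqrt{\tfrac12\log\tfrac1r}\Big),\qquad \sigma_N(r)=2\Big(\frac{(N-3)^2\omega}{2}\log\frac1r\Big)^{-\frac1{N-3}}\quad(N\ge4).$$
For example, $\sigma_4(r)=2\pi/\log(1/r)$.

**Theorem I.** *Let $N\ge3$ and $0<\varepsilon<1$. There are $r_\varepsilon,c_\varepsilon>0$, depending only on $\varepsilon,N,M$, with the following property. If $u\in P(M)$ and*
$$\delta:=\delta_r(u)\ge(1+\varepsilon)\,\sigma_N(r)\quad\text{for some } r<r_\varepsilon,$$
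*then $\partial\Omega$ is regular in the ball of radius $c_\varepsilon\delta^{2+\varepsilon}r$.*

**Theorem II.** *Let $N=2$ and $\kappa=0$. There are $C,c>0$, depending only on $M$, such that if $u\in P(M)$ and $\delta:=\delta_r(u)\ge Cr^{1/2}$ for some $r<1$, then $\partial\Omega$ is regular in the ball of radius $c\delta^2r$.*

**Theorem III.** *Let $\kappa=0$.*

1. *For $N\ge3$ there is $u\in P(1)$ such that $\partial\Omega$ is regular in no ball about the origin, and $\delta_r(u)/\sigma_N(r)\to1$ as $r\to0$.*
2. *For $N=2$ there is a solution such that $\partial\Omega$ is regular in no ball about the origin, and $\delta_r(u)\ge cr^{1/2}$ for small $r$.*
3. *For $N\ge2$ and $r,\delta\in(0,1)$ there is $u\in P(1)$ with $\delta_r(u)=\delta$ such that $\partial\Omega$ is not regular in $B_s$ for any $s>C_N\delta^2r$.*

**Corollary to Theorem III.** *For every $N\ge3$ there is a solution of (1.1), with $\kappa=0$, whose free boundary is not contained in a proper real analytic subset of any neighborhood of the origin.*

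In the plane the free boundary always lies in such a set [GP]. The question in higher dimensions is recorded as open in [CKS, §1].

Thus the modulus is optimal in all dimensions, including its constant when $N\ge3$. The radius in Theorem I is $r^{1+o(1)}$ instead of $r^2$, and its exponent $2+\varepsilon$ cannot be lowered below $2$. We do not prove that the exponent $2$ itself is admissible for $N\ge3$.

For $u\ge0$ the thickness criterion is due to Caffarelli [Ca1], [Ca2]. The result of [CKS] was extended to rough right-hand sides in [PS] and [ALS], again without a sharp modulus. Sakai [Sa] classified the planar singularities. His theorem gives $\delta_r=O(r^{1/2})$ at a singular point of a fixed solution, so the new part of Theorem II is the uniform one-scale statement and its radius.

For $u\ge0$, logarithmic rates at singular points were obtained in [CSV1] and [FS]. Figalli and Serra [FS] also found axially symmetric solutions that approach their blow-up more slowly than any power, and our example is a sign-changing relative of theirs. The singular set without a sign condition is studied in [CS], [CFL] and [JS]. In [JS], Caffarelli's almost convexity estimate is proved under a hypothesis on the size of $\{u<0\}$. Lemma 2.3 below is a qualitative version that needs no such hypothesis.

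We use two ideas from [ALS]: to follow the quadratic part of $u$ through the scales, and to derive decay of $|\Lambda|$ from the fact that $D^2u=0$ a.e. on $\Lambda$.

*Plan of the paper.* At each scale, $u$ is close to a quadratic form plus the potential of $\Lambda$. Away from the regular scale, the width of $\Lambda$ is governed by the lowest eigenvalue of this form. If that eigenvalue is negative, $u$ could simply be negative along the eigenvector, with no contact set there. Section 2 gives the tools to show that this happens on at most one side of the origin. Section 3 contains further lemmas, and Section 4 gives the sharp decay of the eigenvalue. Theorems I–III are proved in Sections 5–7. Section 8 treats the Pompeiu problem.

## 2. The potential of the contact set

Unless otherwise stated, the constants in $\lesssim$ and $\approx$ depend on $N$ and $M$. We write $f\sim g$ for $f/g\to1$. We use the following known results.

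**a)** Solutions with $|u|\le M$ satisfy $|D^2u|\le C$ in $B_{1/2}$, and $|\partial\Lambda|=0$ ([CKS, Theorem I, §§4, 7], [ALS]). After replacing $u$ by $4u(x/2)$ and enlarging $M$, we assume $|D^2u|\le M$ in $B_1$. This is harmless, since $\sigma_N(2r)\sim\sigma_N(r)$. We have $\Delta u+\kappa u=1-\chi_\Lambda$ a.e. Blow-ups about points of $\Lambda$ subconverge in $C^1_{\rm loc}$ to global solutions with $\kappa=0$, and the functions $\chi_\Lambda$ converge in $L^1_{\rm loc}$.

**b)** A global solution with $\kappa=0$ and bounded Hessian is a quadratic polynomial if $|\Lambda|=0$. Otherwise it is nonnegative and convex [CKS, Theorem II]. In that case $\Lambda$ is $\mathbb R^N$, a half-space, an ellipsoid, a paraboloid, or a cylinder over an ellipsoid or a paraboloid [EFW].

**c)** For each $d>0$ there are $r(d),c(d)>0$ such that $\delta_r(u)\ge d$ with $r\le r(d)$ implies that $\partial\Omega$ is regular in $B_{c(d)r}$, and that $u>0$ in $\Omega$ there. This scale-invariant form is what the proof of [CKS, Theorem III] gives. See also [CKS, §7], the proof of [ALS, Theorem 2], and [KN] for analyticity.

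In Sections 2–5 we assume $N\ge3$. Let $\Lambda_*$ be the closure of $\operatorname{int}\Lambda$. Off $\Lambda_*$ we have $\Delta u+\kappa u=1$.

A *subsolution* is a function $h$ with $(\Delta+\kappa)h\ge0$. The functions $(\partial_eu)^\pm$ are subsolutions. By the local maximum principle [GT], a nonnegative subsolution is bounded in the interior by a multiple of its $L^q$ norm, for any $q>0$.

Let $\Gamma(x)=|x|^{2-N}/((N-2)|\mathbb S^{N-1}|)$, and put
$$G_s=\Gamma*\chi_{\Lambda\cap B_s},\qquad U_s=u-G_s,\qquad A(s)=D^2U_s(0),\qquad p_s(x)=\tfrac12x\cdot A(s)x .$$
The eigenvalues $a_1\le\dots\le a_N$ of $A(s)$ have sum $1$. Write $\chi=\chi_{\Lambda\cap B_1}$, and let $d\theta$ be the normalized measure on the sphere. Differentiation gives
$$sA'(s)=\int\chi(s\theta)\,(I-N\theta\otimes\theta)\,d\theta. \tag{2.1}$$

Fix $m>0$ with $\kappa+\sup_{B_{1/2}}|D^3U_1|\le m\lesssim1$. Except in Section 7, we take $m\ge1$. Define
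$$v(s)=\int\chi(s\theta)\,d\theta,\qquad \bar v(s)=\frac{|\Lambda\cap B_s|}{|B_s|},\qquad Z_-(s)=\frac1s\int_0^sv\,dt,\qquad Z_+(s)=ms+s\int_s^1\frac{v}{t^2}\,dt,$$
$$Z=Z_-+Z_+,\qquad \mu=\max(-a_1,0),\qquad Y=\mu+Z .$$
Then $\bar v\lesssim Z\lesssim1$, the function $sZ(s)$ increases, and $Z(s)/s$ decreases. For $1\le T\le1/s$,
$$Z(s)\le\int_{s/T}^{Ts}v\,\frac{dt}t+\frac{Z(s/T)+Z(Ts)}T. \tag{2.2}$$
Since $\bar v(s)\lesssim\delta_s$, by c) we can fix $R_0\le1/16$ such that $\bar v(s)>1/4$ for some $s\le R_0$ implies regularity in $B_{cs}$. All scales below are at most $R_0$.

To work *at scale $s$* means to replace $u,U_{4s},G_{4s}$ by their rescalings $f(sx)/s^2$, which we denote by $u,U,G$. Then
$$u=U+G,\qquad \|U-p_s\|_{C^2(B_3)}+\|G\|_{W^{1,1}(B_4)}+|\Lambda\cap B_4|\lesssim Z(s). \tag{2.3}$$
Indeed, $U(0)=-G(0)$ and $\nabla U(0)=-\nabla G(0)$ are $O(Z_-(4s))$. Moreover $|A(4s)-A(s)|\lesssim Z$, and $|D^3U|\lesssim Z_+(4s)$ in $B_3$.

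Since $G\ge0$, it follows that
$$p_s\le CZ\quad\text{and}\quad G(x)\le\tfrac12\mu|x|^2+CZ\qquad\text{on }\Lambda\cap B_3 . \tag{2.4}$$
Hence $(G-CY)^+$ is subharmonic in $B_3$, and
$$0\le G\lesssim Y\quad\text{in }B_2. \tag{2.5}$$

Our first lemma propagates the contact set. Its barrier is that of [CKS, Lemma 4.2].

**Lemma 2.1.** *There is $\varepsilon_0>0$ with the following property. Let $x\in\operatorname{int}\Lambda$, $E\subset\Lambda$, and $U=u-\Gamma*\chi_E$. Suppose that, for a unit vector $\xi$ and some $b,\varrho>0$,*
$$\partial_\xi U\le-b\varrho\ \text{ in }B_\varrho(x),\qquad |E|\le\varepsilon_0b\varrho^N .$$
*Then $x+t\xi\in\operatorname{int}\Lambda$ for $0\le t\le\varrho/4$.*

*Proof.* Rescale so that $x=0$ and $\varrho=1$, and put $h=-\partial_\xi u/b$. Then $h\ge1-|\nabla\Gamma*\chi_E|/b$. The subsolution $h^-$ therefore has $L^1$ norm $\lesssim\varepsilon_0$, so $h\ge-C\varepsilon_0$ in $B_{3/4}$. Points where $u\ge1/(128N)$ are at distance $\gtrsim1$ from $\Lambda$, so $h\ge1/2\ge u/M$ at such points.

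For $y\in B_{1/2}$ let
$$H(x)=h(x)+\frac1M\Big(\frac{|x-y|^2}{4N}-u(x)\Big).$$
Then $(\Delta+\kappa)H\le0$ in $B_{1/4}(y)\setminus\Lambda$, and $H\ge0$ on $\Lambda$. If $\varepsilon_0$ is small, also $H\ge0$ on $\partial B_{1/4}(y)$. Hence $H(y)\ge0$, that is, $\partial_\xi u\le-bu/M$ in $B_{1/2}$.

Since $u=0$ near the origin, integration gives $u\le0$ in a tube around the segment. There $\Delta u=\chi_\Omega-\kappa u\ge0$. By the strong maximum principle, $u=0$ in the tube. ∎

The next lemma says that the contact set cannot be confined in a direction of concavity.

**Lemma 2.2.** *There are $\varepsilon_1,c_1\in(0,1)$ with the following property. Let $u$ be a solution in $B_4$ with $|D^2u|\le M$, and let $U=u-\Gamma*\chi_{\Lambda\cap B_4}$. Suppose that $\operatorname{int}\Lambda$ meets $B_1$ and that, for a unit vector $e$ and some $b>0$,*
$$|\Lambda\cap B_4|\le\varepsilon_1b,\qquad|\nabla\partial_eU+be|\le\varepsilon_1b\ \text{ in }B_3 .$$
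*Then $|\partial_eU(x)|\ge c_1b$ at some $x\in B_2\cap\operatorname{int}\Lambda$.*

*Proof.* Fix $x^0\in B_1\cap\operatorname{int}\Lambda$. In this proof balls are centered at $x^0$ unless otherwise stated. For $j\ge0$ let $r_j=4^{-j-1}$, $E_j=\Lambda\cap B_{4r_j}$, $U^j=u-\Gamma*\chi_{E_j}$, and
$$d_j=|E_j|/r_j^N,\qquad q_j=(br_j)^{-1}\sup_{B_{3r_j}\cap\operatorname{int}\Lambda}|\partial_eU^j| .$$
We choose $c_0$ small, and then $\varepsilon_1$ small. Suppose $q_0\le c_0$. We show by induction that $q_j\le c_0$ and $d_j\le2^{-j}d_0$ for all $j$. This is absurd, because $x^0\in\operatorname{int}\Lambda$.

Assume both bounds up to the index $j$. Since $|D^2(U^{i+1}-U^i)|\lesssim d_i$ in $B_{3r_{i+1}}$, we have
$$|\nabla\partial_eU^j+be|\le C\varepsilon_1b\quad\text{in }B_{3r_j}.$$

*The bound for $d_{j+1}$.* Rescale $r_j$ to $1$, and write $E=E_j$ and $G=\Gamma*\chi_E$. On $E$ we have $G_e=-\partial_eU^j$. So $(|G_e|-bq_j)^+$ is subharmonic in $B_3$, and $|G_e|\le bq_j+Cd_j$ in $B_2$.

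Let $\psi\ge0$ be a cutoff supported in $B_2$ and equal to $1$ in $B_1$. Integration by parts, which is valid for $G\in W^{2,2}_{\rm loc}$ by approximation, gives
$$\int_E\psi G_{ee}=-\int\psi|\nabla G_e|^2+\frac12\int G_e^2\Delta\psi-\int_E\psi_eG_e\ \le\ C|E|\sup_{B_2}|G_e| .$$
Since $D^2u=0$ a.e. on $\Lambda$, we have $G_{ee}\ge b/2$ a.e. on $E\cap B_2$. Hence $d_{j+1}\le C(c_0+\varepsilon_1)d_j\le d_j/2$.

*The bound for $q_{j+1}$.* Suppose $q_{j+1}>c_0$. After possibly reversing $e$, some $x\in B_{3r_j/4}\cap\operatorname{int}\Lambda$ satisfies $\partial_eU^{j+1}(x)\le-c_0br_j/4$. As $|\nabla(U^{j+1}-U^j)(x)|\lesssim d_jr_j$, we get
$$\partial_eU^j(x+te)\le-c_0br_j/5-bt/2\qquad(0\le t\le r_j).$$
Lemma 2.1 applies repeatedly along this segment, with $\varrho=c_0r_j/20$. Thus $x+r_je\in\operatorname{int}\Lambda$, and $q_j\ge1/2$. This is a contradiction. ∎

Let $g$ be the negative part of the least eigenvalue of $D^2u$ off $\Lambda_*$, and let $g=0$ on $\Lambda_*$. Put $\lambda(s)=\sup_{B_s}g$, so that $D^2u\ge-\lambda(s)I$ in $B_s$.

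**Lemma 2.3.** *We have $g(x)\to0$ as $\operatorname{dist}(x,\Lambda_*)\to0$, uniformly in $u$ and in $x\in B_{1/2}$. Moreover,*
$$\lambda(2s)\lesssim Y(s),\qquad \mu(s)\le\lambda(s)+Cms,\qquad |A(s)|\lesssim1. \tag{2.6}$$

*Proof.* Suppose that $g_j(x_j)\ge c>0$ while $d_j=\operatorname{dist}(x_j,\Lambda_*(u_j))\to0$. Blow up by the factor $d_j$ about a nearest point of $\Lambda_*(u_j)$. The convergence is smooth near the image of $x_j$, so the limit is not convex. By b) it is a polynomial, and its Hessian has an eigenvalue $-b<0$ with eigenvector $e$.

For the rescaled functions, $|\Lambda\cap B_4|\to0$, and $U$ converges to this polynomial in $C^2(B_3)$. Lemma 2.2 gives points of $\Lambda$ where $|\nabla\Gamma*\chi_{\Lambda\cap B_4}|\ge c_1b$. But this gradient is $\lesssim|\Lambda\cap B_4|^{1/N}\to0$. This proves the first claim.

Consequently $g$ is continuous. Off $\Lambda_*$ it is a supremum of solutions of $(\Delta+\kappa)h=0$, so $g$ is a subsolution. At scale $s$ we have $g\le CY+|D^2G|$ a.e. in $B_3$. The weak type $(1,1)$ estimate gives $\|D^2G\|_{L^{1/2}(B_3)}\lesssim Z$. The local maximum principle now yields the first bound in (2.6).

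The other two bounds hold because the mean of $D^2u$ over $B_s$ equals $A(s)-\bar v(s)I/N+O(ms)$. ∎

## 3. Further auxiliary lemmas

**Lemma 3.1.** *If $Y\le E$ on $[s_1,s_2]$ and $E$ is sufficiently small, then $\int_{s_1}^{s_2}(v+Z)\,ds/s\lesssim E$. In particular, $A$ oscillates by at most $CE$ on $[s_1,s_2]$.*

*Proof.* Let $X=\exp(-A/(KE))$, where $K$ is a large constant. By (2.1),
$$s(\operatorname{tr}X)'=\frac1{KE}\int\chi(s\theta)\,(N\theta\cdot X\theta-\operatorname{tr}X)\,d\theta .$$
If $s\theta\in\Lambda$, then $\theta\cdot X\theta\ge e^{-C/K}$ by (2.4) and Jensen's inequality. Since $a_N\ge1/N$, we also have $\operatorname{tr}X\le(N-1)e^{1/K}+e^{-1/(NKE)}$.

For $K$ large and $E$ small, the last factor of the integrand is therefore at least $1/2$, and $0<\operatorname{tr}X\le N$. This bounds $\int v\,ds/s$. By Fubini's theorem, $\int Z\,ds/s\le2\int v\,ds/s+Z(s_1)+Z(s_2)$. ∎

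**Lemma 3.2.** *With $a=a_{N-1}(s)^+$ and $Y=Y(s)$,*
$$\delta_s(u)^2\lesssim Y(a+Y),\qquad\bar v(s)\lesssim\frac{Y}{\log(2+a/Y)} .$$

*Proof.* Work at scale $s$ in an eigenbasis of $A(s)$. By (2.3) and (2.6), $G_{ii}\ge-C(a+Y)$ in $B_2$ for $i<N$. Since $\Delta G\le0$, we get $G_{NN}\le C(a+Y)$. Together with (2.5), this gives $|G_N|^2\lesssim Y(a+Y)$ in $B_1$. On $\Lambda$ we have $a_Nx_N=-G_N+O(Z)$, and the first bound follows.

By (2.4), $\Lambda\cap B_1$ lies in the tube $\{a(x_{N-1}^2+x_N^2)\le CY\}\cap B_1$, whose capacity is $\lesssim1/\log(2+a/Y)$. The potential of $\Lambda\cap B_1$ is $\lesssim Y$. The second bound follows. ∎

**Lemma 3.3.** *Let $0<\gamma<1$ and $0\le s_1<s_2$. If $\bar v\le\eta Y$ on $(s_1,s_2]$, with $\eta$ small depending on $\gamma$, then on this interval*
$$Z(s)\le C_\gamma\big(\eta\mu(s)+Z_-(s_1)(s_1/s)^\gamma+Z_+(s_2)(s/s_2)^\gamma\big).$$
*The middle term is omitted if $s_1=0$.*

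*Proof.* Fix $s$, and let $B$ be the sum of the last two terms in the parentheses. Put $X(t)=\max(t/s,s/t)^\gamma$ and $Q=\sup_{(s_1,s_2]}\bar v/X$. Summing over dyadic intervals in the definition of $Z$ and in (2.1), we find for $t\in(s_1,s_2]$ that
$$Z(t)\le(B+C_\gamma Q)X(t),\qquad|\mu(t)-\mu(s)|\le C_\gamma QX(t).$$
Hence $Q\le\eta(\mu(s)+B+C_\gamma Q)$. Absorb the last term, and take $t=s$. ∎

The next lemma compares three scales.

**Lemma 3.4.** *There is $\beta=\beta(N)\in(0,1/2)$ with the following property. Let $0<\alpha<1/2$, and suppose $\bar v\le1/4$ on $[\rho,R]$. Then*
$$Y(s)\le C_\alpha\big(\lambda(R)+Z(\rho)(\rho/s)^\alpha+Z(R)(s/R)^\beta\big)\qquad(\rho\le s\le R).$$
*In particular, $Y(s)\le C_\alpha\big(Y(R)+Z(\rho)(\rho/s)^\alpha\big)$.*

*Proof.* We use the frequency gap for the Signorini problem. There is $\beta>0$ such that every even homogeneous global solution of degree in $(3/2,2+\beta]$ is a harmonic polynomial of degree $2$ ([ACS], [CSV2], [GaP]).

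By (2.6) it suffices to bound $Z$. Suppose that, along a sequence, the maximum over $[\rho,R]$ of the ratio of $Z$ to the parenthesis tends to infinity. Let it be attained at $s_j$, and put $z_j=Z(s_j)$. The monotonicity of $sZ$ and $Z/s$ gives $s_j/\rho\to\infty$ and $R/s_j\to\infty$. Moreover $\lambda(R)=o(z_j)$ and $\kappa s_j^2=o(z_j)$.

Rescale $s_j$ to $1$. By maximality, (2.6) and (2.1),
$$Y(t)+|A(t)-A(1)|\lesssim z_j\max(t^{-\alpha},t^\beta) \tag{3.1}$$
on intervals exhausting $(0,\infty)$. Here constants may depend on $\alpha$. Now (2.2), with a large fixed $T$, gives
$$|\Lambda\cap B_T|\gtrsim z_j. \tag{3.2}$$

If $z_j\not\to0$, a subsequence converges to a global solution with $|\Lambda|>0$ and $0\in\Lambda$. By b), its contact set has density at least $1/2$ at the origin. This contradicts $\bar v\le1/4$.

So $z_j\to0$. By (3.2) and Lemma 3.2, $a_{N-1}(T)\lesssim z_j$. After a rotation we therefore have $A(1)=e_N\otimes e_N+O(z_j)$. Put $w_j=(u-x_N^2/2)/z_j$.

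By (2.3), (2.5) and (3.1), the $w_j$ are locally bounded. They satisfy $\Delta w_j\le o(1)$ and $D^2_{x'}w_j\ge-o(1)$, and hence $\partial_{NN}w_j\le o(1)$. So they are locally equi-Lipschitz. A subsequence converges locally uniformly to a function $w$ with
$$|w(x)|\lesssim\max(|x|^{2-\alpha},|x|^{2+\beta}).$$

The measure $\nu=-\Delta w=\lim\chi/z_j$ is nonzero by (3.2). On $\Lambda$ we have $w_j=-x_N^2/(2z_j)$, so $\nu$ is supported in $\{x_N=0,\ w\le0\}$. Since $u\ge-\lambda(R)|x|^2/2$, we have $w\ge0$ on $\{x_N=0\}$.

Thus the even part of $w$ solves the Signorini problem and is not harmonic. Its Almgren frequency is nondecreasing, at least $2-\alpha$ at zero, and at most $2+\beta$ at infinity. Both limits are degrees of homogeneous solutions, so both equal $2$. The even part is then homogeneous of degree $2$, and hence harmonic. This is a contradiction. ∎

The sharp constants come from the following concave function:
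$$\Psi(v)=v\Big(\log\frac1v-2\Big)\quad(N=3),\qquad\Psi(v)=\frac1{2(N-3)}\Big(\frac{(N-1)v}\omega\Big)^{\frac2{N-1}}\quad(N\ge4).$$

**Lemma 3.5.** *Fix a unit vector $e$, and let $W(s)=s^{-2}(u-p_s)(se)$. Then $W=J+s\Phi'$ a.e., where $\Phi$ is locally absolutely continuous and*
$$|\Phi|\le C\eta Y+C_\eta Z\qquad\text{for every }\eta\in(0,1/2).$$
*When $v=v(s)$ is small, $J(s)\le(1+Cv^c)\Psi(v)$. If moreover $\Lambda\cap\partial B_s$ is a cap centered at $se$, up to a null set, then $J(s)=(1+O(v^c))\Psi(v)$.*

*Proof.* Let $C_j$ be the Gegenbauer polynomials of index $(N-2)/2$, evaluated at $e\cdot\theta$. Put
$$k(\tau,\theta)=\frac1{N-2}\Big(\tau^N|e-\tau\theta|^{2-N}-\tau^2C_0-\tau C_1-\mathbf 1_{\{\tau>1\}}C_2\Big).$$
Expand $U_1$ to second order at the origin, and use $u(0)=|\nabla u(0)|=0$. This gives
$$W(s)=\int_0^\infty\!\!\int\chi(t\theta)\,k(t/s,\theta)\,d\theta\,\frac{dt}t+O(ms).$$
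Define $\mathcal G(\theta)=\int_0^\infty k(\tau,\theta)\,d\tau/\tau$ and $J(s)=\int\chi(s\theta)\mathcal G(\theta)\,d\theta$. Let
$$\Phi_0(x)=\int_0^\infty\!\!\int_0^\infty\!\!\int\big(\mathbf 1_{\{s<x\}}-\mathbf 1_{\{t<x\}}\big)\chi(t\theta)\,k(t/s,\theta)\,d\theta\,\frac{dt}t\frac{ds}s .$$
By Fubini's theorem, $W-J=s\Phi_0'+O(ms)$. We obtain $\Phi$ by adding to $\Phi_0$ the primitive of the last term with respect to $ds/s$, which is $O(ms)$.

Where $|\log\tau|\ge\eta$ we have $|k|\le C_\eta\min(\tau,1/\tau)$, and this part of $\Phi_0(x)$ is at most $C_\eta Z(x)$. In the remaining part, $|\log(s/x)|<\eta$, and the integral in $t$ and $\theta$ is $\lesssim Y(x)$ by (2.5). This proves the bound on $\Phi$.

Let $\varphi$ be the angle between $\theta$ and $e$. For $N\ge4$, integrating $\Gamma$ along a line gives the fundamental solution of $\mathbb R^{N-1}$. Hence
$$\mathcal G=\frac{\varphi^{3-N}}{(N-3)\omega}\big(1+O(\varphi^{1/2})\big).$$

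For $N=3$, put $t=\cos\varphi$ and $P_2=(3t^2-1)/2$. A primitive of $\tau^2/|e-\tau\theta|$ with respect to $\tau$ is
$$\tfrac12(\tau+3t)|e-\tau\theta|+P_2\log(\tau-t+|e-\tau\theta|).$$
Therefore
$$\mathcal G=P_2\log\frac2{1-t}+\frac{1-7t^2}4-\frac{3t}2=\log\frac2{1-t}-3+O(\varphi).$$

A cap of radius $\varphi$ has measure $\frac{\omega}{N-1}\varphi^{N-1}(1+O(\varphi^2))$, and exactly $(1-t)/2$ when $N=3$. Integration over caps and rearrangement give the claims on $J$. ∎

## 4. The decay of the negative eigenvalue

For small $\ell>0$, let $V(\ell)$ be the small solution of $2\Psi(V)=\ell$. With a small dimensional constant $\bar\ell$, define $\mathcal T$ and $\ell_N$ by
$$\mathcal T(\ell)=\int_\ell^{\bar\ell}\frac{dx}{(N-1)V(x)},\qquad\mathcal T(\ell_N(r))=\log\frac1r .$$
Also put
$$\Theta(\vartheta)=\frac{\vartheta^2}4\log\frac1\vartheta\quad(N=3),\qquad\Theta(\vartheta)=\frac{\vartheta^2}{4(N-3)}\quad(N\ge4).$$
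As $\vartheta\to0$, the potential at the center of a round cylinder of diameter $\vartheta$ and fixed length is $\sim\Theta(\vartheta)/2$. We have
$$\ell_N(r)\sim\Theta(\sigma_N(r)),\qquad\mathcal T((1-\eta)\ell)-\mathcal T(\ell)\gtrsim\frac{\eta\ell}{V(\ell)}\gtrsim\eta|\log\ell| . \tag{4.1}$$
For $N\ge4$ this is immediate, since $\mathcal T(\Theta(\vartheta))=2(\vartheta/2)^{3-N}/((N-3)^2\omega)+\text{const}$. For $N=3$, let $y=\log(1/V)$. Then $\mathcal T=(y-3)^2/2+\text{const}$ and $\ell\sim\Theta(4\sqrt V)$, which gives (4.1).

**Proposition 4.1.** *Given $\eta\in(0,1/2)$ and $C_1\ge1$, there is $c_2>0$ with the following property. Suppose that $\Lambda_*$ meets $B_{4r}$, that $Y(r)\le c_2$, and that*
$$\bar v(s)\le1/4,\qquad Y(r)\le C_1Y(s)\qquad(r\le s\le R_0). \tag{4.2}$$
*Then $(1-\eta)\mu(r)\le\ell_N(r)$ and $Y(r)\le C(N,M,C_1)\,\ell_N(r)$.*

*Proof.* Implicit constants may depend on $C_1$. We choose, in this order, $\eta_1$ small, $\epsilon$ small, $T$ and $K$ large, $D_0$ small, and $c_2$ small. The symbol $C_*$ denotes constants that may depend on all of these except $c_2$.

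*Step 1: a monotone substitute for $Y$.* Put
$$D(s)=Y(r)+\int_r^sZ\,\frac{dt}t,\qquad L=|\log D| .$$
Note that $r\le Z(r)\le c_2$. By Lemmas 2.3, 3.4 and 3.1, there is $s^*\ge1/C_*$ with $D(s^*)\le D_0$.

On $[r,s^*]$ we have $Y\lesssim D$, by (2.1) and the monotonicity of $Z/s$. Conversely, Lemmas 3.1 and 3.4 and (4.2) give $D(s)\lesssim\sup_{[r,s]}Y\lesssim Y(s)$. Thus
$$D\approx Y,\qquad|A(s)-A(r)|\lesssim D(s).$$
Let $s_*$ be the largest $s\in[r,s^*]$ with $DL^2\le a_2(r)$. If there is none, let $s_*=r$.

*Step 2: two small eigenvalues.* We claim that
$$sD'=Z\ge K(N-1)V(D)\qquad\text{for }\max(s_*,4r)<s\le s^* . \tag{4.3}$$
This is clear if $Z\ge\epsilon Y$. Otherwise $b=\mu(s)\approx D$. Also $|a_2(s)|\lesssim L^2b$.

Work at scale $s$, and let $e,e'$ be orthonormal eigenvectors for $a_1,a_2$. By (2.3) and Lemma 2.2, after possibly reversing $e$, there is $x\in B_2\cap\operatorname{int}\Lambda$ with $\partial_eU(x)\le-c_1b$.

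Let $\varrho=c_1/4$. For unit vectors $\xi$ parallel to $e+te'$ with $|t|\le cL^{-2}$, we have $\partial_\xi U\le-b\varrho$ in $B_\varrho(x)$. By Lemma 2.1, the segments of length $\varrho/4$ from $x$ in these directions lie in $\Lambda$. Along them $G=-U$ increases at rate $\gtrsim b$. Hence $G\gtrsim D$ on a planar rectangle with sides comparable to $1$ and $L^{-2}$.

Now average $G$ over this rectangle. If $N=3$, the average of $\Gamma(\cdot-y)$ is $\lesssim\log L$ for every $y$. So $Z\gtrsim D/\log L$, whereas $V(D)\approx D/L$.

If $N\ge4$, the average is $\lesssim L^2d(y)^{4-N-1/N}$, where $d$ is the distance to the plane of the rectangle. Integrating over $\Lambda\cap B_4$, we get
$$D\lesssim L^2Z^{(2-1/N)/(N-2)} .$$
The exponent exceeds $2/(N-1)$, whereas $V(D)\approx D^{(N-1)/2}$. In both cases (4.3) follows for small $D_0$.

*Step 3: one small eigenvalue.* Suppose $s_*>Tr$, and put $s_1=Tr$. On $[r,s_*]$ we have $a_{N-1}\ge a_2\ge DL^2/2$. So Lemma 3.2 gives $\bar v\lesssim Y/\log|\log D_0|$. By Lemma 3.3 and (4.2),
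$$Z(s)\le\tfrac12\epsilon Y(s)+CZ(s_*)(s/s_*)^{1/2}\qquad(s_1\le s\le s_*).$$
Let $s_2$ be the first point of $[s_1,s_*]$ where $Z\ge\epsilon Y$, or $s_2=s_*$ if there is none. Then
$$\log(s_*/s_2)\le2\log\big(D(s_*)/D(s_2)\big)+C_* .$$
If $s_*\le Tr$, we set $s_1=s_2=s_*$. In either case, (4.3) and $V(D)=o(D)$ give
$$\log(1/s_2)\le K^{-1}\mathcal T(D(s_2))+C_* . \tag{4.4}$$
If $s_1=s_2$, then (4.4) gives $\log(1/r)\le\mathcal T(Y(r))$ for small $c_2$, and we are done. So assume $s_1<s_2$. Then $Z\le\epsilon Y$ on $[s_1,s_2]$.

Let $e$ be a unit eigenvector of $A(r)$ for $a_1(r)$, and put $\ell(s)=-e\cdot A(s)e$. If $s\theta\in\Lambda$ with $r\le s\le s_*$, then $\theta\cdot A(r)\theta\lesssim D(s)$ by (2.4). So the component of $\theta$ orthogonal to $e$ is $O(1/L)$. By (2.1),
$$s\ell'=(N-1)v\,(1+O(L^{-2})),\qquad|A(s)e+\ell e|\lesssim D/L . \tag{4.5}$$
Also $A(s)$ is positive on $e^\perp$. Hence $\ell$ is nondecreasing, and $\ell\approx\mu\approx D$ on $[s_1,s_2]$. In particular
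$$\ell(s_1)\ge\ell_0:=\max(\mu(r),cY(r)).$$

*Step 4: a ray in $\Lambda$.* For $s\in[s_1,s_2]$ and $y\in B_{3s}$, (2.3) and (4.5) give
$$\partial_eU_{4s}(y)=-\ell(s)\,y\cdot e+O(\epsilon\,\ell(s)\,s).$$
Apply Lemma 2.2 at scale $s_1$. After possibly reversing $e$, we find $x\in B_{2s_1}\cap\operatorname{int}\Lambda$ with $x\cdot e\ge cs_1$.

At a point $y=x+te$ with $t\ge0$ and $|y|\le2s_2$, take $s=\max(|y|/2,s_1)$. Then $y\cdot e\gtrsim s$. So the two bounds required in Lemma 2.1 hold at $y$, with $\xi=e$ and $\varrho\approx s$. Repeated application shows that all these points $y$ lie in $\Lambda$.

Thus, for $s\in[s_1,s_2]$, the point $se$ is within distance $2s_1$ of $\Lambda\cap B_{2s}$. Since $D^2u\ge-C\ell(s)I$ in $B_{2s}$, we get $u(se)\ge-C\ell s_1^2$. In the notation of Lemma 3.5,
$$W(s)\ge\ell/2-C\ell\,(s_1/s)^2 . \tag{4.6}$$

*Step 5: integration.* Write $V=V(\ell(s))$. By (2.4), $v\lesssim\ell^{1/2}$ on $[s_1,s_2]$. Lemma 3.5 and the concavity of $\Psi$ give
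$$J\le(1+C\ell^c)\big(\ell/2+\Psi'(V)(v-V)\big).$$
Let
$$\phi(\ell)=\frac{1+|\log\ell|^{-2}}{V\Psi'(V)},\qquad\text{so that}\quad \phi\approx\ell^{-1},\quad|\phi'|\lesssim\ell^{-2}.$$
Combining the bound for $J$ with (4.6), we obtain
$$\phi(\ell)\,s\Phi'=\phi(\ell)(W-J)\ge1-\big(1+C|\log\ell|^{-2}\big)\frac vV-C(s_1/s)^2 .$$

Integrate this over $[s_1,s_2]$ against $ds/s$. Since $Z\le\epsilon Y$, Lemma 3.5 gives $|\Phi|\lesssim\eta_1\ell$. After an integration by parts, the left side is therefore at most $C\eta_1|\log\ell_0|$. On the right we use (4.5), together with
$$\int_\ell^{\bar\ell}\frac{dx}{V(x)\log^2x}=o\big(\ell/V(\ell)\big).$$
The result is
$$\log(s_2/s_1)\le\mathcal T(\ell_0)-\mathcal T(\ell(s_2))+C\eta_1\ell_0/V(\ell_0)+C_* .$$

For large $K$ we have $K^{-1}\mathcal T(D(s_2))\le\mathcal T(\ell(s_2))$. Adding (4.4) and using (4.1), we conclude that
$$\log(1/r)\le\mathcal T(\ell_0)+C\eta_1\ell_0/V(\ell_0)+C_*\le\mathcal T((1-\eta)\ell_0).$$
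Hence $(1-\eta)\ell_0\le\ell_N(r)$. ∎

## 5. Proof of Theorem I

We first convert the eigenvalue into a width.

**Lemma 5.1.** *Consider a sequence of solutions, radii $r$, and numbers $\vartheta\to0$. Put $\ell=\Theta(\vartheta)$ and $L=\log(1/\vartheta)$. Suppose that*
$$Y=O(\ell)\ \text{ on }[r/L^2,rL^2],\qquad Z(r)=o(\ell),\qquad\mu(r)\le(1+o(1))\ell .$$
*Then $\delta_r(u)\le(1+o(1))\vartheta$.*

*Proof.* We pass to subsequences freely. Suppose first that $a_1(r)/\ell\to\infty$. By Lemma 3.1 and (2.4), $v=0$ on $[r/L^2,rL^2]$. Then (2.2) gives $Y(r)\lesssim\ell/L^2$, and Lemma 3.2 gives $\delta_r=o(\vartheta)$.

So assume $|a_1(r)|\lesssim\ell$. Work at scale $r$, and put $t=\vartheta/2$. Let $e$ and $e_N$ be unit eigenvectors for $a_1$ and $a_N$, which we may keep fixed after rotations. It suffices to prove that $\limsup|y_N|/t\le1$ for every sequence $y\in\Lambda\cap B_1$.

By (2.3) and the local maximum principle, $|\partial_eu|\lesssim\ell$ in $B_2$. So $u(y+tx)/t^2$ converges to a global solution whose contact set $E\ni0$ is invariant along $e$. By (2.4),
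$$G\le(1+o(1))\,\ell/2\qquad\text{on }\Lambda\cap B_{1+o(1)}. \tag{5.1}$$
In particular $|\Lambda\cap B_4\cap B_d(y)|\lesssim\ell d^{N-2}$ for every $d$.

We claim that $E$ contains no ball of radius greater than $1$, and that for every fixed $K\ge1$
$$\int_{(\Lambda\cap B_4)\setminus B_{Kt}(y)}|x-y|^{1-N}dx\lesssim t/K+o(t). \tag{5.2}$$

*The claim for $N\ge4$.* Here $\ell=t^2/(N-3)$, so (5.2) follows from the volume bound. By (5.1), $\Gamma*\chi_E\le1/(2(N-3))$ in $\operatorname{int}E$. A round cylinder of radius $b$ has potential $b^2/(2(N-3))$ on its axis. Since $E$ is invariant along $e$, the claim follows.

*The claim for $N=3$.* Here $\ell=t^2L$. Fix $0\le\psi\in C_c^\infty$ whose integral over each line parallel to $e$ is at most $1$. For $d\le t^{1/2}$ put
$$I_d(\tau)=\frac1d\int_\Lambda\psi\Big(\frac{x-y-\tau e}d\Big)dx .$$
From $\chi=1-(\Delta+\kappa)u$ and $|\partial_eu|\lesssim\ell$ we get $|I_d'|\lesssim\ell$. Hence $I_d(\tau)=I_d(0)+o(t^2)$ for $|\tau|\le L^{-2}$. By Fubini's theorem,
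$$(1+o(1))\,G(y)\ge\int_{Ld<|\tau|<L^{-2}}\frac{I_d(\tau)}{4\pi|\tau|}\,d\tau=\frac{I_d(0)+o(t^2)}{2\pi}\log\frac1{L^3d}.$$
Together with (5.1), this gives $|\Lambda\cap B_d(y)|\lesssim t^2d$ for $d\le t^{1/2}$. Larger distances contribute $O(\ell/t^{1/2})=o(t)$ to (5.2), so (5.2) holds. Taking $d=t$, we get $\int_E\psi\le\pi$ for every such $\psi$. So the cross-section of $E$ has area at most $\pi$, and the claim follows.

*Conclusion.* By (5.2),
$$\nabla G(y+tx)/t\to F(x):=\int_E\nabla\Gamma(x-z)\,dz .$$
Since $Z=o(t)$, (2.3) gives $A(r)y/t\to-F(0)$. The gradient of the limit solution is $A_\infty x+F(x)-F(0)$, where $A_\infty=\lim A(r)$. If $|E|=0$, it follows that $y_N/t\to0$.

Otherwise, b), the claim and (5.2) show that $E$ is a cylinder over an ellipsoid of dimension at least two, whose shortest semi-axis is at most $1$. Let $x^*$ be a center of $E$. By the classical formula for the attraction of an ellipsoid, $F=-A_E(x-x^*)$ in $E$. Here $A_E$ is diagonal in the axes of $E$, and shorter axes have strictly larger eigenvalues.

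The gradient of the limit solution vanishes on $E$, so $A_\infty=A_E$. Hence $e_N$ is the direction of a shortest axis, and $y_N/t\to-x_N^*$. Since $0\in E$, we have $|x^*_N|\le1$. ∎

*Proof of Theorem I.* Constants may now depend on $\varepsilon$. If the theorem fails, there is a sequence with $r\to0$ and $\delta=\delta_r(u)\ge(1+\varepsilon)\sigma_N(r)$ for which $\partial\Omega$ is not regular in a ball of radius $o(\delta^{2+\varepsilon}r)$. By c), $\delta\to0$. Put
$$\vartheta=\frac{\delta}{1+\varepsilon},\qquad\ell=\Theta(\vartheta),\qquad L=\log\frac1\vartheta,\qquad\rho=\vartheta^{2+\varepsilon}r,\qquad R=\vartheta^{-9}r .$$
Then $R\to0$, and $\bar v\le1/4$ on $[\rho,R_0]$ by the choice of $R_0$. By (4.1), $\ell_N(r)\le(1+o(1))\ell$ and $\ell_N(R)\lesssim\ell$.

Let $\alpha=(1+\varepsilon/4)/(2+\varepsilon)$, which lies in $(1/3,1/2)$. Put
$$P=(\rho/r)^\alpha=\vartheta^{1+\varepsilon/4}.$$

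*Step 1: a rough bound.* Suppose that $\Lambda_*$ misses $B_R$. Then $|D^3u|\lesssim1/R$ in $B_{R/2}$, so $|D^2u(0)x|\lesssim r^2/R$ on $\Lambda\cap B_r$. This gives $\delta\lesssim\vartheta^9$, which is false. So $\Lambda_*$ meets $B_R$, and Lemmas 2.3 and 3.4 give $Y(R)\to0$.

By Lemma 3.4, $Y(R)\lesssim Y(s)+\vartheta^3$ for $R\le s\le R_0$. Hence either $Y(R)\lesssim\vartheta^3$, or Proposition 4.1 applies at the radius $R$. In both cases $Y(R)\lesssim\ell$. Therefore, by (2.6) and Lemma 3.4,
$$\mu(s)\lesssim\ell,\qquad Y(s)\lesssim\ell+(\rho/s)^\alpha\qquad(\rho\le s\le R).$$

*Step 2: removing the influence of the scale $\rho$.* Let $a=a_{N-1}(r)^+$, and let $K$ be a large constant. If $a\le KP$, then Lemma 3.2 gives $\delta=O(P)=o(\vartheta)$, which is false.

So we can define $s_1\in(\rho,r)$ by $(\rho/s_1)^\alpha=a/K$. On $[s_1,R]$ we have $Y\lesssim a/K$. By Lemmas 3.1 and 3.2, $a_{N-1}\ge a/2$ and $\bar v\lesssim Y/\log K$ there. Fix $K$ so large that Lemma 3.3 applies with $\gamma=2\alpha$. Then
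$$Y(s)\lesssim\ell+a^{-1}(\rho/s)^{2\alpha}\qquad(s_1\le s\le R). \tag{5.3}$$

Lemma 3.2 now gives $\vartheta^2\lesssim a\ell+P^2$. Hence $a\gtrsim1/L$ and $s_1\lesssim L^3\rho$. Returning to (5.3), we find that $Y\lesssim\ell$ on $[r/L^2,rL^2]$. On this interval $\bar v=o(\ell)$ by Lemma 3.2. Then (2.2) gives $Z(r)=o(\ell)$.

*Step 3: the sharp bound.* If $\Lambda_*$ missed $B_{4r}$, then (2.3) with $G=0$ would give $\delta\lesssim Z(r)=o(\vartheta)$. So $\Lambda_*$ meets $B_{4r}$.

If $\mu(r)\le Z(r)$, then $\mu(r)=o(\ell)$. Otherwise (2.6) gives $Y(r)\le2\mu(r)\lesssim Y(s)$ for $r\le s\le R_0$, and Proposition 4.1 applies at the radius $r$. In both cases $\mu(r)\le(1+o(1))\ell$.

Lemma 5.1 now gives $\delta\le(1+o(1))\vartheta$. This contradicts $\delta=(1+\varepsilon)\vartheta$. ∎

*Remark.* If $u\ge0$, then Theorem I holds with $\sigma_N(r^2)$ in place of $\sigma_N(r)$. Indeed, (4.6) then holds for both $e$ and $-e$, and we may average the two inequalities. The kernel becomes $(\mathcal G(\theta)+\mathcal G(-\theta))/2$, and $\mathcal G(-e)=0$ when $N=3$. So $\Psi(v)$ is replaced by $\Psi(v/2)$, and the last step of Proposition 4.1 bounds $2\log(1/r)$. The extremal solutions in Theorem III(1) must therefore change sign.

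## 6. Proof of Theorem II

The argument uses the Schwarz function, as in [Sa].

*Step 1: normalization.* Fix a small $\eta$, and let $d=\eta^4$ and $s=r(d)$. If $\delta_s\ge d$, then c) gives regularity in a fixed ball, and we are done.

Otherwise the logarithmic potential of $\Lambda\cap B_s$ has gradient $\lesssim\eta^2s$. After subtracting it from $u$, we obtain a function with Laplacian $1$ in $B_s$. Expand this function, rescale by $\eta s$, and rotate. We may then assume
$$|\nabla u(x)-(a_1x_1,a_2x_2)|\le1/100\ \text{ in }B_2,\qquad a_1+a_2=1,\quad a_2\ge1/2 .$$
Since $\delta_r\le2$ and the constant $C$ in the theorem may be taken large, we may also assume $r<1/8$.

*Step 2: a conformal map.* Write $z=x_1+ix_2$ and $O=B_1\setminus\Lambda$. The continuous function
$$\zeta=x_1-\partial_1u+i\,\partial_2u$$
is holomorphic in $O$, equals $x_1$ on $\Lambda$, and satisfies $|\zeta-a_2z|\le1/100$. It therefore has degree one over $\mathbb D=\{|w|<1/4\}$. It cannot take a constant value in $\mathbb D$ on a component of $O$, since the boundary of that component would lie in a line.

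So each nonreal $w\in\mathbb D$ has exactly one preimage $f(w)$ in $B_1$. By the open mapping theorem, each real $w\in\mathbb D$ has at most one preimage in $O$.

Let $\mathcal K=\zeta(\Lambda\cap B_1)\cap\mathbb D$, a subset of $\mathbb R$. Above each $\xi\in\mathcal K$ there are points of $\partial\Lambda$. Each of them is a limit of $f(w)$ along nonreal $w\to\xi$. Hence $\xi$ has no preimage in $O$. It follows that $f$ is holomorphic in $\mathbb D\setminus\mathcal K$, and that $\operatorname{Re}f(w)\to\xi$ as $w\to\xi\in\mathcal K$.

Put $f^*(w)=\overline{f(\bar w)}$, and define
$$T=\frac{f-f^*}{2i},\qquad S=\frac{f+f^*}2-w,\qquad\text{so that}\quad f=w+S+iT .$$
Both functions are bounded by $2$ and real on $\mathbb R\setminus\mathcal K$. At points of $\mathcal K$, both $\operatorname{Im}T$ and $\operatorname{Re}S$ tend to zero.

By Schwarz reflection, $T$ and $Q=-S^2$ extend holomorphically to $\mathbb D$ and are real on $\mathbb R$. Moreover $Q\ge0$ on $\mathcal K$ and $Q\le0$ on $\mathbb R\setminus\mathcal K$. The points of $\partial\Lambda$ above $\xi\in\mathcal K$ satisfy $x_2=T(\xi)\pm\sqrt{Q(\xi)}$.

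Consider an interval on which $Q>0$. The region between the two graphs $T\pm\sqrt Q$ lies either in $\Lambda$ or in $O$. In the second case the two graphs would be removable for $\zeta$, and $\zeta$ would take nonreal values twice. So the region lies in $\Lambda$.

Near such an interval, $f$ maps the upper half-plane to the upper side of the graph of $T+\operatorname{Im}S(\cdot+i0)$. Hence
$$\operatorname{Im}S(\xi+i0)>0\qquad\text{where }Q(\xi)>0. \tag{6.1}$$
With $F(x)=Q(x_1)-(x_2-T(x_1))^2$, we have shown that $\{F>0\}\subset\Lambda\subset\{F\ge0\}$ in $B_{1/8}$.

*Step 3: the estimate.* Since $0\in\partial\Lambda$, we have $F(0)=0$. Put $\rho=|\nabla F(0)|$. The derivatives of $F$ are bounded, so $\partial\Omega$ is regular in $B_{c\rho}$ by the implicit function theorem. Also $\sqrt{Q(0)}+|Q'(0)|\lesssim\rho$. Therefore
$$Q(w)=qw^2+O(\rho^2+\rho r+r^3)\quad\text{for }|w|\le r,\qquad q=Q''(0)/2.$$

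Suppose that $qr^2$ exceeds a large multiple of $\rho^2+\rho r+r^3$. Then $Q/(qw^2)$ is close to $1$ on $|w|=r$. On the upper semicircle, $S=\pm i\sqrt q\,w\,(Q/(qw^2))^{1/2}$ with a fixed sign. So $\operatorname{Im}S$ has opposite signs at $r$ and $-r$, contrary to (6.1).

Hence $Q\le C(\rho^2+\rho r+r^3)$ on $[-r,r]$. The graph of $T$ is within $Cr^2$ of its tangent there, and so
$$\delta\lesssim\rho/r+(\rho/r)^{1/2}+r^{1/2}.$$
If $2\ge\delta\ge Cr^{1/2}$ with $C$ large, this gives $\rho\gtrsim\delta^2r$. ∎

## 7. Proof of Theorem III

*Proof of parts 2 and 3.* The image of the unit disc under $z+z^2/2$ is a cardioid. It has a Schwarz function, and so it carries a solution near its cusp [Sh]. At distance $r$ from the cusp, the complement has width comparable to $r^{3/2}$. This proves part 2.

For part 3, take an ellipsoid with one semi-axis $r/2$ and the others $\delta r/2$, with the origin at an end of the long axis. By Newton's theorem it is the contact set of a global solution. This solution is convex by b), so $|u|\le1$ in $B_1$. Clearly $\delta_r=\delta$. Regularity in $B_s$ implies $cs\le\mathrm{MD}(\Lambda\cap B_s)\le C\delta\sqrt{rs}$, and hence $s\le C\delta^2r$. ∎

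*Proof of part 1.* We impose the obstacle on a slab only, and then optimize the position of the slab.

*Step 1: a family of solutions.* Let $b>0$ be small. For $|a|\le b$ and $|\tau|\le1$, put
$$q_a(x)=\frac{(1+b)|x'|^2}{2(N-1)}-\frac b2x_N^2+a,\qquad S_\tau=\{\tau\le x_N\le4\}.$$
Let $w$ be the least nonnegative superharmonic function on $\mathbb R^N$ with $w\ge-q_a$ on $S_\tau$. Let $u_{a,\tau}=q_a+w$.

We use the standard properties of this obstacle problem. The function $w$ is continuous, tends to zero at infinity, and is harmonic off $S_\tau\cap\{u_{a,\tau}=0\}$. These properties characterize it among superharmonic majorants of $-q_a$ on $S_\tau$. In the open slab, $\Delta u_{a,\tau}=\chi_{\{u_{a,\tau}>0\}}$. The function $u_{a,\tau}$ is axially symmetric, nonincreasing in $\tau$, and $1$-Lipschitz in $a$.

It is also nondecreasing in $|x'|$. To see this, let $\tilde x$ be the reflection of $x$ in a plane $\{x_1=c\}$ with $c>0$. In $\{x_1>c\}$, the function $u_{a,\tau}(x)-u_{a,\tau}(\tilde x)$ is superharmonic where it is negative, because $\tilde x$ is then not a contact point. By the maximum principle it is nonnegative.

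The contact points lie in a tube of radius $O(\sqrt b)$, whose capacity tends to zero with $b$. Hence $w\lesssim b$ and $\|w\|_{W^{1,1}(B_5)}=o(b)$ as $b\to0$.

Call $(a,\tau)$ *admissible* if $u_{a,\tau}(\tau e_N)>0$. In that case $u_{a,\tau}>0$ on the plane $\{x_N=\tau\}$. So $u_{a,\tau}$ solves (1.1) in $\{x_N<4\}$, with $\Lambda_*\subset S_\tau$.

For such a pair, $\partial_Nw$ is harmonic off $\Lambda_*$ and equals $bx_N$ on $\Lambda_*$. Hence $|\partial_Nw|\lesssim b$ in $B_2$. Below $S_\tau$ the function $w$ is harmonic, so $w((\tau-\eta)e_N)=o(b)$ for each fixed small $\eta>0$. Thus $w(\tau e_N)=o(b)$, and
$$a\ge b\tau^2/2-o(b)\qquad\text{for admissible pairs.} \tag{7.1}$$

*Step 2: a singular point.* The pairs $(a,0)$ with $a>0$ are admissible. Let $a_*$ be the infimum of $a$ over admissible pairs, and take admissible pairs $(a_j,\tau_j)\to(a_*,\tau_*)$. By (7.1), $a_*>-b$ and $|\tau_*|<1$. By a), we may assume that $u_j=u_{a_j,\tau_j}$ converges in $C^1(B_3)$ to a solution $u$.

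The minimality of $a_*$ and the Lipschitz dependence on $a$ imply that
$$u_{a_j,\tau}(\tau e_N)\to0\qquad\text{for each }|\tau|\le1. \tag{7.2}$$
For $\tau<\tau_*$ and large $j$ we have $u_j\le u_{a_j,\tau}$, so $u(\tau e_N)\le0$. On the other hand, $u\ge0$ on $S_{\tau_*}$. Hence $u(\tau_*e_N)=0$ and $\partial_Nu(\tau_*e_N)\ge0$.

Suppose this derivative is positive. Then, for some $\tau>\tau_*$ and all large $j$, we have $u_j>0$ on the axis between the heights $\tau_j$ and $\tau$, and therefore on the whole layer between them. Thus $u_j=u_{a_j,\tau}$. Since $u(\tau e_N)>0$, this contradicts (7.2). So $\tau_*e_N\in\Lambda$.

Translate this point to the origin, and let $\Omega=B_1\setminus(\Lambda\cap\{x_N\ge0\})$. Then $u\in P(1)$. The negative axis lies in $\Omega$, and $u\le0$ on it near the origin. By c), the origin is not a regular point, and $\bar v\le1/4$ on $(0,R_0]$.

*Step 3: slow decay.* In $B_1$, the function $U_1$ differs from the translate of $q_{a_*}$ by a harmonic function with $L^1$ norm $o(b)$. Also $|\Lambda\cap B_1|=o(b)$. So we may take $m=o(b)$. Then
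$$Z_+(R_0)=o(b),\qquad A(R_0)=D^2q_{a_*}+o(b),\qquad Y(R_0)=o(1).$$

By Lemma 3.4 with $\rho\to0$, the function $Y$ is uniformly small on $(0,R_0]$. By Lemma 3.1, $A(s)$ stays close to $D^2q_{a_*}$. Put $\ell(s)=-A_{NN}(s)$, so that $\mu=\ell^+$ by symmetry. Lemmas 3.2 and 3.3 give
$$Z(s)\le o(1)\,\mu(s)+o(b)\,s^{1/2}\qquad(b\to0).$$
Now $\ell(R_0)\sim b$, and $\ell$ changes by at most $CZ(s)$ on $[s/2,s]$. Induction over dyadic scales gives $\ell(s)\ge cbs^{1/4}$. We fix such a small $b$. From now on, $o(\cdot)$ refers to $s\to0$.

If $0\notin\Lambda_*$, then $\partial_{NN}u(0)=-\ell(s)<0$ for small $s$. This is impossible, since $u\ge0$ on the positive axis. So $0\in\Lambda_*$, and $Y(s)\to0$ by Lemmas 2.3 and 3.4. Applying Lemmas 3.2 and 3.3 on shorter and shorter intervals $(0,s_2]$, we obtain $Z=o(\ell)$.

*Step 4: the shape of the cusp.* By (2.4), $\Lambda_*\cap\partial B_s$ lies within angle $O(\ell^{1/2})$ of $e_N$. Thus
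$$s\ell'=(N-1)v\,(1+O(\ell)).$$
By (2.3) and Lemma 2.1, $\operatorname{int}\Lambda$ is preserved by upward translation near the origin. Its section at height $s>0$ is therefore a disc of radius $\varrho(s)>0$, and $\varrho$ is nondecreasing. In particular $u(se_N)=0$, and the spherical sections are caps.

At scale $s$ we have $G(e_N)\sim\ell/2$. The part of $\Lambda$ outside the layer $|x_N-1|<\eta$ contributes at most $C_\eta Z=o(\ell)$ to this value. Inside the layer, $\Lambda$ lies between round cylinders of radii $\varrho((1\pm\eta)s)/s$, up to a null set. Since $\ell((1\pm\eta)s)\sim\ell(s)$ and $\eta$ is arbitrary, we get
$$\Theta(2\varrho(s)/s)\sim\ell(s),\qquad v(s)\sim V(\ell(s)). \tag{7.3}$$

For $N\ge4$, integrating $s\ell'\sim(N-1)V(\ell)$ gives $\ell(r)\sim\ell_N(r)$.

For $N=3$ we need one more term. In Lemma 3.5 we now have $W=\ell/2$ and $J=(1+O(v^c))\Psi(v)$. Since $\Psi''(v)=-1/v$, (7.3) gives
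$$\frac{s\Phi'}{V\Psi'(V)}=1-\frac vV+o\Big(\frac1{|\log\ell|}\Big).$$
Integrate this against $ds/s$, from $r$ to a fixed radius. Here $\Phi=o(\ell)$ and $ds/s\approx|\log\ell|\,d\ell/\ell$. We obtain
$$\log(1/r)=\mathcal T(\ell(r))+o(|\log\ell(r)|).$$
By (4.1), again $\ell(r)\sim\ell_N(r)$.

In all cases, (4.1) and (7.3) give $2\varrho(r)/r\sim\sigma_N(r)$. The set $\Lambda\cap B_r$ contains the origin and a disc of radius $(1-o(1))\varrho(r)$ at height $(1-o(1))r$. Hence $\delta_r\ge(1-o(1))\sigma_N(r)$. The reverse bound follows from Theorem I. ∎

*Proof of the Corollary.* Take the solution just constructed. Let $F$ be real analytic near the origin and vanish on $\partial\Omega$. Restrict $F$ to a plane through the axis, with coordinates $(x_1,x_N)$.

If the restriction is not identically zero, write its lowest homogeneous part as $x_1^k\tilde F$, of total degree $d$, with $\tilde F(0,1)\ne0$. Then
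$$0=s^{-d}F(\varrho(s),s)=(\varrho(s)/s)^k\big(\tilde F(0,1)+o(1)\big)+O(s).$$
This is impossible, because $\sigma_N(s)$ decays more slowly than every power of $s$. Hence $F$ vanishes on every such plane, and $F\equiv0$. ∎

## 8. Application to the Pompeiu problem

After a dilation, the failure of the Pompeiu property for a bounded domain $\Omega$ leads to the problem
$$\Delta u+u=\chi_\Omega\ \text{ in }\mathbb R^N,\qquad u=|\nabla u|=0\ \text{ in }\mathbb R^N\setminus\Omega ; \tag{8.1}$$
see [W] and [CKS, §7]. Williams [W] proved that $\partial\Omega$ is analytic if it is Lipschitz. In [CKS] this hypothesis was relaxed to the thickness condition with an unspecified modulus. Theorem I with $\kappa=1$, applied about a boundary point, gives an explicit condition.

**Theorem IV.** *Let $N\ge3$, let $\Omega$ admit a solution of (8.1), and let $z\in\partial\Omega$. If*
$$\limsup_{r\to0}\frac{\mathrm{MD}(B_r(z)\setminus\Omega)}{r\,\sigma_N(r)}>1,$$
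*then $\partial\Omega$ is an analytic hypersurface near $z$.*

For example, it suffices that the complement of $\Omega$ contain a cusp with tip $z$ congruent to
$$\{0<x_N<c,\ \ |x'|\le x_N|\log x_N|^{-\gamma}\},\qquad(N-3)\gamma<1 .$$
In $\mathbb R^3$ every exponent $\gamma$ is allowed.
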